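\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Coloured corner processes: universality, positivity and a second phase}
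\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ascending LLT process of rank $n$ with a fixed number of rows, as its second specialization grows. For the Plancherel specialization and $0<q<1$, Aggarwal, Borodin and Wheeler showed that it converges to $n$ GUE corners processes together with a distribution on interlacing colourings.

We find the limit for every positive $q\neq1$ and for general nonnegative specializations, with the optimal rate in total variation. For $q<1$ their limit is universal. For $q>1$ the colours bind together, and the limit is a single GUE corners process whose points carry independent affine Mallows marks. Both limits occur, on opposite sides, in random $n$-tilings of the Aztec diamond. We also prove their positivity conjecture for the distribution on colourings.

Our main tools are an expansion of nested contour integrals into strings, and the affine braid group action on coherent sheaves on the Springer resolution.
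\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}

The eigenvalues of the corners of a GUE matrix form an interlacing array, the GUE corners process. It describes Schur processes with few rows and a large specialization, and random tilings near a point where the arctic curve touches the boundary \cite{JN,OR,AG}.

Aggarwal--Borodin--Wheeler \cite{ABW23} replaced the Schur polynomials by the LLT polynomials \cite{LLT}, which describe $n$ colours of particles interacting through a parameter $q$. For $0<q<1$ and the Plancherel specialization, they proved that the particles separate into $n$ bundles. The bundles converge to independent GUE corners processes, and the colours converge to an explicit distribution $\PP_{\rm col}$. They conjectured that the weights of $\PP_{\rm col}$ are polynomials in $q$ with nonnegative coefficients, divided by a power of $[n]_q!$. They also predicted that the same limit appears in the $n$-tilings of the Aztec diamond introduced by Corteel--Gitlin--Keating \cite{CGK}.

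Subsequent work has concerned the support of $\PP_{\rm col}$. Gaetz--Gao \cite{GG} related it to Schubert calculus and settled the enumerative conjectures of \cite{ABW23}, and Blitvi\'c--Petrov \cite{BP} related it to the Genocchi medians. A different marked GUE corners process arises in periodic dimer models \cite{BB}. To our knowledge the positivity conjecture and the tiling prediction have remained open, and the case $q>1$ has not been analysed.

Here we extend the limit theorem to general specializations and to all $q\ne1$, and we prove the positivity conjecture. (At $q=1$ the colours are independent Schur processes.) For $q>1$ the limit is of a different kind. As a result, the tiling prediction is true on one side of the Aztec diamond and false on the opposite side.

\subsection{LLT processes}

Fix integers $n,N\geq1$ and a real $q>0$. We identify an $n$-tuple of partitions $\lambda$ with the configuration in which colour $i$ occupies the sites $\lambda^{(i)}_j-j+N$, $j\geq1$. Let $u_{z,i}$ be the operator that moves a particle of colour $i$ from $z$ to $z+1$, with weight
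\begin{align}\label{move}
q^{\#\{j>i\,:\ \text{colour $j$ is present at $z$}\}}.
\end{align}
It gives zero if colour $i$ is absent from $z$ or present at $z+1$. The row operator $\Gamma(x)$ applies the factors $1+xu_{z,i}$ in increasing lexicographic order of $(z,i)$. It is one row of the vertex model of \cite{ABW21,CGKM,ABW23}: for each $i<j$, a factor $q$ arises whenever a path of colour $i$ leaves a vertex to the right and colour $j$ passes through that vertex. The matrix elements of $\Gamma(x_1)\Gamma(x_2)\cdots$ from $\nu$ to $\lambda$ are the LLT symmetric functions $\GG_{\lambda/\nu}$. We write $\GG_\lambda=\GG_{\lambda/\emptyset}$.

Among the $K$ rightmost particles of each colour, count the pairs in which the smaller colour lies strictly to the right. For large $K$, let $\psi(\lambda)$ be this count for $\lambda$ minus the count for $\emptyset$. Put $\GG^*_{\lambda/\nu}=q^{\psi(\nu)-\psi(\lambda)}\GG_{\lambda/\nu}$.

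A nonnegative specialization $\rho$ is given by summable sequences $\alpha_i,\beta_i\geq0$ and a number $\gamma\geq0$. We define its generating function $H$ and its \emph{size} $t$ by
\[
H(y)=\sum_{k\geq0}h_k(\rho)y^k=e^{\gamma y}\prod_i\frac{1+\beta_iy}{1-\alpha_iy},
\qquad
t=\gamma+\sum_i\alpha_i+\sum_i\frac{\beta_i}{(1+\beta_i)^2}.
\]
Set $\tilde H(w)=\prod_{k=0}^{n-1}H(q^kw)$. If $\alpha_i\max(1,q^{n-1})<1$ for all $i$, then
\begin{align}\label{process}
\PP\big(\lambda^{[1]},\dots,\lambda^{[N]}\big)
=\tilde H(1)^{-N}\,\GG^*_{\lambda^{[N]}}(\rho)\prod_{m=1}^N\GG_{\lambda^{[m]}/\lambda^{[m-1]}}(1),
\qquad\lambda^{[0]}=\emptyset,
\end{align}
is a probability measure. The case $H(y)=e^{ty}$, $q<1$ is the one studied in \cite{ABW23}.

Each component of $\lambda^{[m]}$ has at most $m$ rows, and we call the $m$ rightmost particles of each colour \emph{active}. Let $\ell^{[m]}_1\leq\cdots\leq\ell^{[m]}_{nm}$ be their positions. Let $c^{[m]}$ be the word formed by their colours, with tied particles listed by increasing colour.

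\subsection{Two discrete distributions}

Let $L=nm$ and $d=n\binom m2$. Consider the Demazure--Lusztig operators
\[
T_i=q+(y_{i+1}-qy_i)\partial_i,\qquad \partial_if=\frac{f-s_if}{y_i-y_{i+1}},\qquad 1\leq i<L,
\]
where $s_i$ exchanges $y_i$ and $y_{i+1}$. For words $c$ containing each colour $m$ times, define polynomials $\Psi_c(y_1,\dots,y_L)$ by
\begin{align}\label{Psi}
\Psi_{1^m2^m\cdots n^m}=\prod_{b=1}^n\ \prod_{(b-1)m<i<j\leq bm}(y_j-qy_i),
\qquad
\Psi_{s_ic}=T_i\Psi_c\quad\text{if }c_i<c_{i+1}.
\end{align}

Given words $c^{[m-1]}$ and $c^{[m]}$, cut each into $n$ bundles of equal length. In every bundle, insert the $m-1$ (lower) letters of the first word between the $m$ (upper) letters of the second. The words \emph{interlace} if the upper and lower letters of each colour alternate, starting with an upper one. A colour is \emph{in transit} at a point if equally many of its upper and lower letters lie to the left of that point.

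Let $\mathcal T_N(n)$ be the set of sequences $\bc=(c^{[1]},\dots,c^{[N]})$ in which consecutive words interlace. Let $\upsilon(\bc)$ count, over all $N$ rows, the pairs formed by an upper letter and a smaller colour in transit at that letter. With $Q=((q^{n-1})^N,\dots,q^N\text{-fold},\dots)$ denoting the vector that lists each of $q^{n-1},\dots,q,1$ exactly $N$ times, in this order, set
\begin{align}\label{Pcol}
\cP(\bc)=q^{\upsilon(\bc)-\inv(c^{[N]})}\,\frac{\Psi_{c^{[N]}}(Q)}{(1-q)^{n\binom N2}},
\qquad
\PP_{\rm col}(\bc)=\frac{\cP(\bc)}{([n]_q!)^{N^2}},
\qquad
[n]_q!=\prod_{i=1}^n\frac{1-q^i}{1-q}.
\end{align}
This is the distribution of \cite[Corollary 1.7]{ABW23}; the exponents of $q$ are matched in Section 7.7 there. We use the sum rule of \cite[Theorem 1.6 and Section 7]{ABW23}, which in this notation reads
\begin{align}\label{sumrule}
\sum_{c^{[N+1]}}\cP\big(\bc,c^{[N+1]}\big)=([n]_q!)^{2N+1}\,\cP(\bc),\qquad N\geq0,\qquad\cP(\emptyset)=1.
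\end{align}

The second distribution is needed for $q>1$. For $p\in\ZZ^n$ put
\[
s(p)=\sum_ip_i,\qquad \fl(p)=\sum_{i<j}\big(|p_i-p_j|-\mathbf 1_{p_i>p_j}\big),\qquad \tau p=(p_n+1,p_1,\dots,p_{n-1}).
\]
The map $\tau$ preserves $\fl$ and raises $s$ by one. Thus $p$ is determined by $s(p)$ and by its \emph{shape} $\eta(p)=\tau^{-s(p)}p$, which lies in the root lattice $\{s=0\}$. On that lattice $\fl$ is the length of the minimal coset representative in the affine symmetric group. By Bott's formula \cite{Bott},
\[
\PP_{\rm aff}(\eta)=q^{-\fl(\eta)}\prod_{i=1}^{n-1}(1-q^{-i})
\]
is a probability measure when $q>1$. We call it the affine Mallows measure.

\subsection{Asymptotics}

The GUE corners process of rank $N$ has density
\[
f_N(x^{[N]})=(2\pi)^{-N/2}\prod_{i<j}\big(x^{[N]}_j-x^{[N]}_i\big)\prod_je^{-(x^{[N]}_j)^2/2}
\]
on interlacing real arrays $x^{[1]}\prec\cdots\prec x^{[N]}$. We denote its law by $\mathrm{GUE}_N$.

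Let $\sm_b$ and $\sigma_b^2$ be the mean and variance of the distribution with generating function $H(q^{n-b}w)/H(q^{n-b})$. Let $\sm$ and $\sigma^2$ be those of $\tilde H(w)/\tilde H(1)$. In total variation statements, an independent uniform variable on $[0,1)$ is added to each integer coordinate before it is rescaled.

\begin{thm}[Proved in Sections \ref{sec:small} and \ref{sec:large}]\label{thm:main}
Fix $n$, $N$, a positive $q\neq1$, and $\delta>0$. There is a constant $C$ such that the following holds for every $\rho$ of size $t>0$ with $\sup_i\alpha_i\cdot\max(1,q^{n-1})\leq1-\delta$.
\begin{enumerate}
\item[(a)] Let $q<1$, and put $x^{[m]}_{b,j}=\big(\ell^{[m]}_{(b-1)m+j}-\sm_b\big)/\sigma_b$ for $1\leq b\leq n$ and $1\leq j\leq m\leq N$. The law of $(x,\bc)$ is within $Ct^{-1/2}$ of $\mathrm{GUE}_N^{\otimes n}\otimes\PP_{\rm col}$ in total variation.
\item[(b)] Let $q>1$. Let $p^{[m]}_j\in\ZZ^n$ list, colour by colour, the position of the $j$-th active particle from the left in $\lambda^{[m]}$. Put $x^{[m]}_j=\big(s(p^{[m]}_j)-\sm\big)/\sigma$ and $\eta^{[m]}_j=\eta(p^{[m]}_j)$. The law of $(x,\eta)$ is within $Ct^{-1/2}$ of $\mathrm{GUE}_N\otimes\PP_{\rm aff}^{\otimes N(N+1)/2}$ in total variation.
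\end{enumerate}
\end{thm}

In case (b) the $n$ particles of $p^{[m]}_j$ stay at distance $O(1)$ from each other, and we call $p^{[m]}_j$ a \emph{molecule}. The rate is optimal, because the density of each coordinate of $x$ is constant on intervals of length $\asymp t^{-1/2}$. Some restriction on the $\alpha_i$ is needed: a single $\alpha_i$ very close to the critical value produces exponential fluctuations.

\subsection{Positivity}

\begin{thm}[Proved in Section \ref{sec:pos}]\label{thm:pos}
For every word $c$ and all integers $a_1\geq\cdots\geq a_L$, the quotient $\Psi_c(q^{a_1},\dots,q^{a_L})/(1-q)^d$ is a nonzero Laurent polynomial in $q$ with nonnegative integer coefficients. For every $\bc\in\mathcal T_N(n)$, the weight $\cP(\bc)$ is a nonzero element of $\mathbb N[q]$.
\end{thm}

Summing over the lower rows of $\bc$ proves \cite[Conjecture 1.8]{ABW23}. The theorem also shows that $\PP_{\rm col}$ charges all of $\mathcal T_N(n)$. Moreover, it realizes $\PP_{\rm col}$ through $N^2$ independent Mallows permutations.

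\begin{cor}\label{cor:mallows}
There are maps $\phi_N:\mathfrak S_n^{N\times N}\to\mathcal T_N(n)$, not depending on $q$, that send the product of the measures $q^{\inv(\pi)}/[n]_q!$ to $\PP_{\rm col}$. They can be chosen so that the first $N$ rows of $\phi_{N+1}$ equal $\phi_N$ of the $N\times N$ corner.
\end{cor}

\subsection{Tilings of the Aztec diamond}

Consider the random $n$-tiling of the Aztec diamond of rank $M$ with interaction parameter $q$. We use the white--pink model of \cite{CGK}, normalized as in \cite[Section 2]{KN}, with weights $1$ and $\beta>0$ on the two classes of horizontal dominoes. Number the diagonals from $0$ at the south-east side. Let $\lambda^{[m]}$ be the $n$-tuple of partitions on diagonal $2m-1$. Define $x$, $\bc$ and $\eta$ as in Theorem \ref{thm:main}, with $H(y)=(1+\beta y)^M$.

\begin{thm}[Proved in Section \ref{sec:aztec}]\label{thm:aztec}
Fix $n,N,q,\beta$ and let $M\to\infty$.
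\begin{enumerate}
\item[(a)] If $q<1$, then $(x,\bc)$ converges in law to $\mathrm{GUE}_N^{\otimes n}\otimes\PP_{\rm col}$.
\item[(b)] If $q>1$, then $x$ converges in law to $\mathrm{GUE}_N$. On each fixed diagonal the shapes converge to independent samples of $\PP_{\rm aff}$.
\item[(c)] The same statements hold at the north-west side, for the holes with the order of colours reversed, and with $(q,\beta)$ replaced by $(q^{-1},q^{n-1}\beta)$.
\end{enumerate}
\end{thm}

\subsection{Methods and remaining questions}

Theorem \ref{thm:main} starts from the integral formula of \cite{ABW21,ABW23}. Part (a) follows the saddle point computation of \cite{ABW23}, with uniform estimates added. Part (b) uses the expansion into bound states that goes back to Heckman--Opdam \cite{HO}, in the form given by Borodin--Corwin \cite{BC}.

For Theorem \ref{thm:pos} we show that $\Psi_c$ is the $K$-polynomial of a Cohen--Macaulay module. The $\Psi_c$ are components of the level one qKZ solution, whose rational limit was linked to orbital varieties by Di Francesco--Zinn-Justin \cite{DZ}. Our vanishing criterion adapts the braid positivity of exotic sheaves, due to Bezrukavnikov \cite{Bez} and Bezrukavnikov--Mirkovi\'c \cite{BM}; see also \cite{Achar}. Davis--Mason-Brown \cite{DMB} proved a related Cohen--Macaulay property for Hodge filtrations, which we do not use.

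We do not treat the window $q=1+O(t^{-1/2})$ or the other two sides of the Aztec diamond. We also do not construct the maps $\phi_N$ explicitly.

\section{LLT polynomials}

In this section we recall the Cauchy identity and the integral formula, and then establish three properties of $\Psi_c$.

\subsection{Specializations and the Cauchy identity}\label{ssec:spec}

The operator with matrix elements $\GG_{\lambda/\nu}(\rho)$ is
\[
\exp\Big(\gamma\sum_{z,i}u_{z,i}\Big)\prod_i\Gamma(\alpha_i)\prod_i\Gamma(-\beta_i)^{-1}.
\]
Since $u_{z,i}^2=0$, the operator $\Gamma(-\beta)^{-1}$ applies the factors $1+\beta u_{z,i}$ in \emph{decreasing} order. Hence $\GG_{\lambda/\nu}(\rho)\geq0$. The skew Cauchy identity \cite{Lam,CGKM,ABW21} states that
\begin{align}\label{cauchy}
\sum_\kappa\GG_{\kappa/\lambda}(x)\,\GG^*_{\kappa/\nu}(\rho)=\tilde H(x)\sum_\pi\GG^*_{\lambda/\pi}(\rho)\,\GG_{\nu/\pi}(x).
\end{align}
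It follows that \eqref{process} is a probability measure.

\subsection{Integral formula}

We write $\oint$ for the average over a product of circles centred at $0$. Put
\[
I(F)=\oint F(y)\prod_{1\leq i<j\leq L}\frac{y_j-y_i}{y_j-qy_i},
\]
where the radii satisfy $|y_j|>q|y_i|$ for $i<j$, and $H$ is holomorphic on discs containing the circles.

\begin{prop}[\cite{ABW21,ABW23}]\label{prop:int}
Let each component of $\lambda$ have at most $N$ rows, and let $L=nN$. Let $\ell$ and $c$ be the positions and colours of the $L$ active particles. Then $\psi(\lambda)=\inv(c)-\binom n2\binom N2$, and
\begin{align}\label{int}
\GG_\lambda(\rho)=I\Big(y^{-\ell}\,\Psi_c(y)\prod_{j=1}^LH(y_j)\Big).
\end{align}
\end{prop}

\begin{proof}
The first claim is the definition of $\psi$. The second is the formula of \cite[Section 5.3]{ABW23} in the form derived in Section 6.6.1 there. By Sections 3.5 and 7.9 of that paper, its function $g^c_\Delta$ equals $q^{-L(L+1)/2}(q-1)^L\Psi_c$.

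The derivation is written for $H=e^{ty}$ and distinct positions. However, it uses only the symmetry of $\prod_jH(y_j)$ and the shortest permutation that sorts the positions. It therefore covers every $H$, and it covers ties with our convention. Degree by degree in $\rho$, both sides are polynomials in $q$, so the identity holds for all $q$.
\end{proof}

\subsection{The polynomials $\Psi_c$}

Let $\lambda^\circ\in\ZZ^L$ consist of $n$ copies of $(0,1,\dots,m-1)$. Let $\Sigma$ be the set of integer points in the convex hull of its permutations. For a composition $\kappa$ of $L$, let $w\circ\kappa$ be the concatenation of the \emph{strings} $(w_a,qw_a,\dots,q^{\kappa_a-1}w_a)$.

\begin{lem}\label{lem:Psi}
{\rm(a)} All exponents occurring in $\Psi_c$ lie in $\Sigma$.

{\rm(b)} $\Psi_c$ vanishes if $(y_{i_0},\dots,y_{i_n})=(w,qw,\dots,q^nw)$ for some $i_0<\cdots<i_n$.

{\rm(c)} If $c$ is a concatenation of $m$ permutations of $1,\dots,n$, then
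\[
\Psi_c\big(w\circ(n,\dots,n)\big)=q^{\inv(c)}\prod_{1\leq a<b\leq m}\ \prod_{k=1}^n(w_b-q^kw_a).
\]
\end{lem}

\begin{proof}
(a) In the product \eqref{Psi}, the exponents in each block are score sequences of tournaments, so they lie in $\Sigma$. The exponents of $T_iy^\nu$ lie on the segment $[\nu,s_i\nu]$.

(b) This is the usual wheel condition. It holds for the product \eqref{Psi}, since two consecutive indices $i_k,i_{k+1}$ share a block. Next, $T_if$ is a combination of $f$ and $(y_{i+1}-qy_i)s_if$ with denominator $y_{i+1}-y_i$. If $f$ satisfies the condition, then at a generic wheel $s_if$ vanishes unless $i$ and $i+1$ both belong to the wheel. In that case $y_{i+1}=qy_i$.

(c) We have $T_if=qf$ wherever $y_{i+1}=qy_i$. It therefore suffices to treat $c=(1,\dots,n,\dots,1,\dots,n)$, for which $\inv(c)=\binom n2\binom m2$. By (b), the left side vanishes on the $d$ hyperplanes $w_b=q^kw_a$. It has degree $d$, so it is a constant multiple of the product.

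Let $\ell$ be the increasing rearrangement of $\lambda^\circ$, and apply \eqref{int} with $N=m$, $\lambda=\emptyset$ and $H=1$. Since $\ell$ is the smallest element of $\Sigma$ in dominance order, the coefficient of $y^\ell$ in $\Psi_c$ is $1$. No other element of $\Sigma$ has sums $0,n,\dots,(m-1)n$ over consecutive groups of $n$ entries. Hence the coefficient of $\prod_aw_a^{n(a-1)}$ on the left side is $q^{\binom n2\binom m2}$.
\end{proof}

\section{Positivity}\label{sec:pos}

In this section we lift the recursion \eqref{Psi} to complexes of coherent sheaves and show that each complex is a Cohen--Macaulay sheaf. Sections \ref{ssec:springer}--\ref{ssec:vanish} contain the general tools, and Section \ref{ssec:CM} applies them.

\subsection{The Springer resolution}\label{ssec:springer}

Let $G=GL_L(\CC)$ and $W=\mathfrak S_L$, with longest element $w_0$. Let $\cN$ be the variety of pairs $(X,V_\bullet)$, where $V_\bullet$ is a complete flag in $V=\CC^L$ and $XV_i\subset V_{i-1}$ for all $i$. The group $\CC^*$ scales $X$. Let $D$ be the bounded derived category of $G\times\CC^*$-equivariant coherent sheaves on $\cN$, and let $\DD=R\mathcal{H}om(-,\cO)$. Put $\cO(\lambda)=\bigotimes_i(V_i/V_{i-1})^{-\lambda_i}$. We call $\lambda$ dominant if it is weakly decreasing, and antidominant if it is weakly increasing.

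Restriction to the standard flag identifies $D$ with the derived category of graded $B$-equivariant modules over $R=\CC[\mathfrak n]$. Here $B$ is the upper triangular subgroup and $\mathfrak n$ is the space of strictly upper triangular matrices. The class $[A]\in\ZZ[q^{\pm1},y^{\pm1}]$ of an object is its $K$-polynomial. In this notation $[\cO(\lambda)]=y^\lambda$, the coordinate $X_{ij}$ has degree $qy_i/y_j$, and the grading shift $\langle1\rangle$ multiplies classes by $q$.

We write $A\approx A'$ for isomorphism up to a grading shift, and we include all grading shifts in $\Hom^k$. The symbol $\langle\cdots\rangle$ around a list of objects denotes closure under extensions and grading shifts.

The space $\Hom^\bullet(\cO(\mu),\cO(\nu))$ is the cohomology of the torus-invariant part of $\Lambda(\mathfrak n^*)\otimes R\otimes\CC_{\nu-\mu}$. Therefore
\begin{align}\label{hom}
\Hom^\bullet(\cO(\mu),\cO(\nu))=0\quad\text{unless $\nu\leq\mu$ in dominance order.}
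\end{align}

\subsection{The braid group action}

Let $Z_i\subset\cN\times\cN$ consist of the pairs with the same $X$ and with $V_j=V'_j$ for $j\neq i$. Let $\sU_i$ and $\sT_i$ be the functors with kernels $\cO_{Z_i}$ and $\cO_{Z_i}\otimes(\cO(-e_i)\boxtimes\cO(e_{i+1}))$. Let $\theta_\lambda$ be tensor product with $\cO(\lambda)$.

\begin{thm}[\cite{Riche}, {\cite[Sections 1.3--1.6]{BR}}; see also \cite{KT}]\label{thm:BR}
Up to grading shifts, $\sT_i$ is inverse to $\sU_i$, and the functors $\sU_i,\theta_\lambda$ satisfy the relations of the extended affine braid group. These are the braid relations among the $\sU_i$, the relation $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$, and
\[
\sU_i\theta_\lambda=\theta_\lambda\sU_i\quad\text{if }\lambda_i=\lambda_{i+1},\qquad
\theta_\lambda=\sU_i\theta_{s_i\lambda}\sU_i\quad\text{if }\lambda_i=\lambda_{i+1}+1.
\]
\end{thm}

The references treat $SL_L$. The case of $GL_L$ follows by decomposing under the centre. For $w\in W$ we define $\sU_w$ and $\sT_w$ along a reduced word, so that $\sT_w^{-1}\approx\sU_{w^{-1}}$.

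Put $\mathsf a_i=e_i-e_{i+1}$. Let $\iota:\cN_i\to\cN$ be the divisor $\{XV_{i+1}\subset V_{i-1}\}$, whose ideal sheaf is $\cO(\mathsf a_i)\langle1\rangle$. Forgetting $V_i$ gives a $\mathbb P^1$-bundle $\pi$ with total space $\cN_i$. The bundle $\cO(\lambda)$ has degree $\lambda_i-\lambda_{i+1}$ on its fibres. With all functors derived, set
\[
\sP_i=\iota_*\pi^*\pi_*\iota^*,\qquad\sE_i=\theta_{e_{i+1}}\sP_i\,\theta_{-e_i}.
\]
The variety $Z_i$ is the union of the diagonal and $\cN_i\times_\pi\cN_i$, which meet normally along $\cN_i$. Restricting $\cO_{Z_i}$ to either component gives a short exact sequence. These two sequences, and the twist of the second by $\cO(-e_i)\boxtimes\cO(e_{i+1})$, give triangles
\begin{align}\label{tri}
\sE_iA\to\sU_iA\to A,\qquad
\theta_{\mathsf a_i}A\langle1\rangle\to\sU_iA\to\sP_iA,\qquad
A\langle1\rangle\to\sT_iA\to\sE_iA.
\end{align}
Cohomology on $\mathbb P^1$ gives $[\sE_iA]=(y_{i+1}-qy_i)\partial_i[A]$. Hence $[\sT_iA]=T_i[A]$.

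\begin{lem}\label{lem:rank1}
{\rm(a)} Both $\sU_i\cO(\lambda)$ and $\sT_i\cO(\lambda)$ are extensions of shifts of $\cO(\nu)$ with $\nu\in[\lambda,s_i\lambda]$.

{\rm(b)} If $\lambda_i\leq\lambda_{i+1}$, then $\sU_i\cO(\lambda)$ is an extension of one copy of $\cO(s_i\lambda)$, in cohomological degree $0$, and shifts of $\cO(\nu)$ with $\nu$ strictly between $\lambda$ and $s_i\lambda$.

{\rm(c)} $\sU_i^2A\in\langle A,\sU_iA,\sU_iA[1]\rangle$.

{\rm(d)} $\DD\sT_i\approx\sU_i\DD$.
\end{lem}

\begin{proof}
Let $k=\lambda_i-\lambda_{i+1}$. For $k\geq0$, the object $\sP_i\cO(\lambda)$ is an extension of the sheaves $\iota_*\cO(\lambda-j\mathsf a_i)$ with $0\leq j\leq k$. For $k<0$, it is an extension of the objects $\iota_*\cO(\lambda+j\mathsf a_i)[-1]$ with $0<j<-k$. Also $\iota_*\cO(\nu)\in\langle\cO(\nu),\cO(\nu+\mathsf a_i)[1]\rangle$.

The first and third triangles in \eqref{tri} now give (a). They also give (b) for $k=0$, since then $\sE_i\cO(\lambda)=0$. The second triangle gives (b) for $k<0$. Part (c) follows from the first and third triangles applied to $\sU_iA$.

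For (d), the canonical bundle of $\cN$ is trivial up to grading. By Grothendieck duality, $\DD\sU_i\DD$ has kernel $\cO_{Z_i}^\vee[\dim\cN]$. The adjoint of $\sU_i$, which is its inverse, has the transposed kernel. The two agree because $Z_i$ is symmetric.
\end{proof}

\subsection{A vanishing criterion}\label{ssec:vanish}

\begin{prop}\label{prop:vanish}
Suppose that $\Hom^{k}(\cO(\mu),\sU_wA)=0$ for all $k>0$, all $w\in W$ and all antidominant $\mu$. Then $\sU_v\sU_wA\in D^{\leq0}$ for all $v,w\in W$.
\end{prop}

\begin{proof}
We use the Coxeter presentation of the extended affine braid group \cite[Chapter 3]{Mac}. Its generators $\sU_y$ are indexed by $y\in W\ltimes\ZZ^L$, and they multiply when lengths add. We take the length zero generator $\omega$ defined by $\theta_{e_1}=\sU_1\cdots\sU_{L-1}\omega$. Then $\theta_\lambda=\sU_{t_\lambda}$ for dominant $\lambda$, and the translation $t_\lambda$ is the shortest element of $t_\lambda W$.

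Let $\mathsf B^+$ be the monoid generated by the $\sU_y$. Let $\mathcal C$ be the class of objects $A'$ with $\Hom^{>0}(\cO,\mathsf bA')=0$ for all $\mathsf b\in\mathsf B^+$. It is stable under $\mathsf B^+$. It therefore suffices to show that $A\in\mathcal C$ and $\mathcal C\subset D^{\leq0}$.

\emph{Step 1: $A\in\mathcal C$.} Lemma \ref{lem:rank1}(c) also holds for the affine generator $\omega\sU_1\omega^{-1}$. By induction on word length, every $\mathsf bA$ is an extension of objects $\sU_yA[k]$ with $k\geq0$, up to grading.

Write $y=uy_0w$ with $u,w\in W$ and lengths adding, where $y_0$ is shortest in $WyW$. This double coset contains a dominant $t_\lambda$, and $t_\lambda=u'y_0$ with $u'\in W$ and lengths adding. Since $\sU_i\cO\cong\cO$,
\[
\Hom^\bullet(\cO,\sU_yA)=\Hom^\bullet(\cO,\sU_{y_0}\sU_wA)=\Hom^\bullet(\cO,\theta_\lambda\sU_wA)=\Hom^\bullet(\cO(-\lambda),\sU_wA).
\]
This vanishes in positive degrees by hypothesis.

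\emph{Step 2: $\mathcal C$ is stable under tensoring with representations of $G$.} The functors commute with tensoring by $V$, so $V\otimes\cO\approx\sT_{w_0}(V\otimes\cO)$. The bundle $V\otimes\cO$ is filtered by the $\cO(-e_j)$. By Lemma \ref{lem:rank1}(b), $\cO(-e_j)\approx\sU_{j-1}\cdots\sU_1\cO(-e_1)$. Hence $V\otimes\cO\in\langle\sT_w\cO(-e_1):w\in W\rangle$. For $A'\in\mathcal C$ and $\mathsf b\in\mathsf B^+$ we have
\[
\Hom^{>0}(\sT_w\cO(-e_1),\mathsf bA')=\Hom^{>0}(\cO,\theta_{e_1}\sU_{w^{-1}}\mathsf bA')=0.
\]
It follows that $V^*\otimes A'\in\mathcal C$. Twists by $\det^{\pm1}$ belong to $\mathsf B^+$, and every irreducible representation is a summand of some $(V^*)^{\otimes k}\otimes\det^j$.

\emph{Step 3: $\mathcal C\subset D^{\leq0}$.} Let $A'\in\mathcal C$ and let $\lambda$ be dominant. By Step 2, every isotypic component of $H^{>0}(\cN,A'\otimes\cO(\lambda))$ vanishes. The variety $\cN$ is projective over an affine variety, and $\cO(\lambda)$ is ample for strictly dominant $\lambda$. Serre's theorem gives $A'\in D^{\leq0}$.
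\end{proof}

\subsection{Cohen--Macaulay sheaves}\label{ssec:CM}

Let $P\supset B$ be the parabolic subgroup with $n$ blocks of size $m$. Its Weyl group is $W_P=\mathfrak S_m^n$, whose longest element $w_P$ has length $d$. Let $\cF$ be the restriction of $\cO(\lambda^\circ)$ to the subvariety
\[
\cN_P=\{XV_{bm}\subset V_{(b-1)m}\ \text{for all }b\},
\]
which has codimension $d$.

Put $\Sigma'=\Sigma\setminus W\lambda^\circ$. Let $D_\Sigma$ and $D_{\Sigma'}$ be the triangulated subcategories generated by the line bundles with weights in $\Sigma$ and $\Sigma'$. By Lemma \ref{lem:rank1}(a), both are stable under all $\sU_i$ and $\sT_i$.

\begin{lem}\label{lem:F}
{\rm(a)} $\cF\in D_\Sigma$, $[\cF]=\Psi_{1^m\cdots n^m}$, and $\DD\cF\approx\cF\otimes\det^{j}[-d]$ for some $j$.

{\rm(b)} $\sT_i\cF\approx\cF[-1]$ if $s_i\in W_P$.

{\rm(c)} $\Hom^k(\cO(\nu),\cF)=0$ for all $k$ if $\nu\in\Sigma'$, and for all $k>d$ if $\nu\in W\lambda^\circ$.
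\end{lem}

\begin{proof}
(a) The weights in the Koszul resolution of $\cF$ are the exponents of the terms of the product \eqref{Psi}. The dual sheaf has weight $-\lambda^\circ$ minus the sum of the positive roots of $W_P$. This equals $\lambda^\circ-(m-1,\dots,m-1)$.

(b) The subvariety $\cN_P\subset\cN_i$ is a union of fibres of $\pi$, on which $\cF$ has degree $-1$. The cohomology sheaves of $\iota^*\cF$ are $\cF$ in degree $0$ and $\theta_{\mathsf a_i}\cF\langle1\rangle$ in degree $-1$. Hence $\sP_i\cF$ is concentrated in degree $-1$. Likewise $\sE_i\cF$ has exactly two cohomology sheaves, in degrees $\pm1$, each $\approx\cF$.

The second triangle in \eqref{tri} gives $\mathcal H^1(\sU_i\cF)=0$. So the connecting map $\cF\to\mathcal H^1(\sE_i\cF)$ of the first triangle is onto. It is a map of line bundles on $\cN_P$, so it is an isomorphism. Thus $\sU_i\cF\approx\cF[1]$.

(c) We apply the Borel--Weil--Bott theorem to $\cO(\lambda^\circ-\nu)$ on $P/B$. Adding $(m-1,\dots,0)$ in each block turns this weight into $(m-1,\dots,m-1)-\nu$. So the cohomology vanishes if $\nu$ has two equal entries in a block.

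The entries of $\nu\in\Sigma$ lie in $[0,m-1]$. The only remaining case is therefore $\nu\in W_P\lambda^\circ$, where we get the trivial representation in a single degree at most $d$. Finally, $H^\bullet(P,\CC[\mathfrak n_P])=\CC$ for the nilradical $\mathfrak n_P$. Indeed, the centre of the Levi subgroup fixes only the constants in $\Lambda(\mathfrak n_P^*)\otimes\CC[\mathfrak n_P]$.
\end{proof}

For a word $c$, let $v\in W$ be the shortest element taking $1^m\cdots n^m$ to $c$. Put $\cF_c=\sT_v\cF$. Then $[\cF_c]=\Psi_c$, and $v$ is shortest in $vW_P$.

\begin{thm}\label{thm:CM}
The object $\cF_c$ is a nonzero Cohen--Macaulay sheaf of codimension $d$.
\end{thm}

\begin{proof}
We first claim that
\begin{align}\label{key}
\Hom^k(\cO(\mu),\sT_w\cF)=0\qquad\text{for $k>d$, $w\in W$ and $\mu$ antidominant.}
\end{align}
An antidominant weight that dominates an element of $\Sigma$ itself lies in $\Sigma$. Since $\sT_w\cF\in D_\Sigma$, the case $\mu\notin\Sigma$ follows from \eqref{hom}.

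For $\mu\in\Sigma$ we rewrite the space as $\Hom^k(\sU_{w^{-1}}\cO(\mu),\cF)$. By Lemma \ref{lem:F}(c), $\Hom^\bullet(-,\cF)$ kills $D_{\Sigma'}$, which settles $\mu\in\Sigma'$. If $\mu\in W\lambda^\circ$, then Lemma \ref{lem:rank1}(b) applies at each step of a reduced word for $w^{-1}$, because $\mu$ is antidominant. So $\sU_{w^{-1}}\cO(\mu)\approx\cO(w^{-1}\mu)$ in $D/D_{\Sigma'}$, and Lemma \ref{lem:F}(c) gives \eqref{key}.

Now put $A=\sT_{w_0}\cF[d]$. We have $\sU_wA\approx\sT_{ww_0}\cF[d]$, so by \eqref{key} the object $A$ satisfies the hypothesis of Proposition \ref{prop:vanish}. By Lemma \ref{lem:F}(b), $\cF_c\approx\sT_{vw_P}\cF[d]$, which is of the form $\sU_wA$. The same holds for $\cF$ itself. Hence both $\cF_c$ and $\sU_v\cF$ lie in $D^{\leq0}$. By Lemmas \ref{lem:rank1}(d) and \ref{lem:F}(a), $\DD\cF_c\approx\sU_v\cF\otimes\det^j[-d]$. Thus
\[
\cF_c\in D^{\leq0},\qquad\DD\cF_c\in D^{\leq d}.
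\]

The kernels do not change $X$, so $\cF_c$ is supported on $\{X^n=0\}$. Every nilpotent orbit $O$ satisfies $\dim(O\cap\mathfrak n)=\frac12\dim O$ \cite{Spa}. The largest orbit with $X^n=0$ has dimension $L^2-nm^2$. So the support of $\cF_c$ has codimension at least $\binom L2-\frac12(L^2-nm^2)=d$.

On objects whose support has codimension at least $d$, the functor $\DD$ maps $D^{\leq k}$ into $D^{\geq d-k}$. Hence $\cF_c$ is concentrated in degree $0$ and $\DD\cF_c$ in degree $d$, which is the Cohen--Macaulay property. Finally, $\cF_c\neq0$ because $\sT_v$ is an equivalence.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:pos} and Corollary \ref{cor:mallows}}

View $\cF_c$ as an $R$-module and set $y_i=q^{a_i}$. The variable $X_{ij}$ then has degree $1+a_i-a_j\geq1$. Extend scalars along the finite free map $X_{ij}\mapsto Y_{ij}^{1+a_i-a_j}$ to a polynomial ring with all variables in degree one. This preserves the $K$-polynomial, the codimension and the length of a minimal free resolution. We obtain a nonzero Cohen--Macaulay module of codimension $d$.

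Its quotient by a maximal regular sequence of linear forms is finite-dimensional, with Hilbert series $\Psi_c(q^{a_1},\dots,q^{a_L})/(1-q)^d$. This proves the first statement of the theorem. Applying it to $Q$ shows that each $\cP(\bc)$ is a nonzero element of $\mathbb N[q^{\pm1}]$. By \eqref{sumrule} these elements sum to a polynomial, so no negative powers occur. The theorem is proved.

For the corollary, suppose that $\phi_N$ has been defined so that the total inversion number has generating function $\cP(\bc)$ on each fibre $\phi_N^{-1}(\bc)$. On the $(N+1)\times(N+1)$ arrays whose corner lies in this fibre, the generating function is the right side of \eqref{sumrule}. Since each term on the left side lies in $\mathbb N[q]$, these arrays can be distributed, degree by degree, among the extensions of $\bc$. This defines $\phi_{N+1}$. \qed

\section{Asymptotics for $q<1$}\label{sec:small}

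We first give a local limit estimate that serves both regimes, and then prove Theorem \ref{thm:main}(a). From now on $L=nN$ and $d=n\binom N2$. We may assume that $t$ is large. The constants $\epsilon>0$ and $C$, and all implied constants, depend only on $n,N,q,\delta$.

\subsection{A local limit estimate}\label{ssec:local}

Let $r$ range over a small neighbourhood of the interval with endpoints $1$ and $q^{n-1}$. Then
\begin{align}\label{var}
(r\partial_r)^2\log H(r)=\gamma r+\sum_i\frac{\alpha_ir}{(1-\alpha_ir)^2}+\sum_i\frac{\beta_ir}{(1+\beta_ir)^2}\asymp t.
\end{align}
Treating the factors of $H$ one at a time shows that the next derivative is $O(t)$ in a fixed complex neighbourhood. It also shows that
\begin{align}\label{decay}
|H(re^{{\tt i}\theta})|\leq H(r)e^{-\epsilon t\theta^2},\qquad|\theta|\leq\pi.
\end{align}

\begin{lem}\label{lem:gauss}
Let each of $H_1,\dots,H_k$ be either $\tilde H$ or one of the functions $H(q^jw)$, $0\leq j<n$. Let $\sm_b$ and $\sigma_b^2$ denote the mean and variance attached to $H_b$. Let $A$ be a fixed holomorphic function near the unit torus in $\CC^{kN}$. For integers $s_{b,j}$, put $x_{b,j}=(s_{b,j}-\sm_b)/\sigma_b$ and $|x|=\sum|x_{b,j}|$. Then
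\begin{multline*}
\oint A(w)\prod_{b=1}^k\Bigg(\prod_{i<j}(w_{b,j}-w_{b,i})\prod_{j=1}^Nw_{b,j}^{-s_{b,j}}\frac{H_b(w_{b,j})}{H_b(1)}\Bigg)\\
=\prod_{b=1}^k\sigma_b^{-N(N+1)/2}\cdot\Bigg(A(1,\dots,1)\prod_{b=1}^kf_N(x_b)+O\big(t^{-1/2}e^{-|x|}\big)\Bigg).
\end{multline*}
\end{lem}

\begin{proof}
In each variable put $w=e^{\zeta/\sigma_b}$ with $\zeta=\pm1+{\tt i}\theta$, choosing the sign of the corresponding $x$. By \eqref{var} and \eqref{decay}, the factor $w^{-s}H_b(w)/H_b(1)$ is $O(e^{-|x|-\epsilon\theta^2})$ on the whole circle. For $|\theta|\leq t^{1/6}$ it equals $e^{\zeta^2/2-x\zeta}(1+O(t^{-1/2}|\zeta|^3))$.

Replacing $A(w)$ by $A(1,\dots,1)$, and $w_{b,j}-w_{b,i}$ by $(\zeta_{b,j}-\zeta_{b,i})/\sigma_b$, costs a factor $t^{-1/2}$ times a polynomial in $|\zeta|$. For each $b$, what remains is
\[
\int\prod_{i<j}(\zeta_j-\zeta_i)\prod_je^{\zeta_j^2/2-x_j\zeta_j}\frac{d\zeta_j}{2\pi{\tt i}}
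=\prod_{i<j}(\partial_{x_i}-\partial_{x_j})\prod_j\frac{e^{-x_j^2/2}}{\sqrt{2\pi}}=f_N(x).\qedhere
\]
\end{proof}

A top row $x$ admits $O\big((t^{1/2}(1+|x|))^{kN(N-1)/2}\big)$ interlacing integer arrays beneath it. So the errors in Lemma \ref{lem:gauss}, summed over all such arrays, total $O(t^{-1/2})$.

Let $\PP_0$ be the claimed limiting density evaluated at lattice points, multiplied by the volume of a lattice cell. This density is a polynomial times a Gaussian on a polyhedral cone. Hence $\PP_0$, spread over the cells, is within $O(t^{-1/2})$ of the limit in $L^1$. Since $\PP$ has total mass one, it suffices in both regimes to find a set $\mathcal G$ of arrays such that
\begin{align}\label{goal}
\PP_0(\mathcal G)=1-O(t^{-1/2}),\qquad\sum_{\mathcal G}|\PP-\PP_0|=O(t^{-1/2}).
\end{align}

\subsection{Proof of Theorem \ref{thm:main}(a)}

Let $\mathcal G$ consist of the arrays such that $\bc\in\mathcal T_N(n)$, the positions strictly interlace within each bundle, and all $|x^{[m]}_{b,j}|\leq t^{1/4}$. The first condition in \eqref{goal} follows from \eqref{sumrule}. By \eqref{var}, the centres satisfy $\sm_1\geq\epsilon t$ and $\sm_{b+1}-\sm_b\geq\epsilon t$, so the bundles are disjoint.

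In row $m$, one path of each colour starts at the site $N-m$ and travels right. The number of travelling paths drops from $n-b+1$ to $n-b$ at each upper particle of bundle $b$, and it rises back at each lower one. Pairs of paths sharing a horizontal edge therefore contribute the exponent
\[
\sum_{b=1}^n(n-b)\Bigg(\sum_{j=1}^m\ell^{[m]}_{(b-1)m+j}-\sum_{j=1}^{m-1}\ell^{[m-1]}_{(b-1)(m-1)+j}\Bigg)-(N-m)\binom n2.
\]
The remaining factors of $q$ are counted by $\upsilon$. We sum over $m$ and use Proposition \ref{prop:int}. Writing $\ell=\ell^{[N]}$ and $c=c^{[N]}$, we get
\[
\PP=q^{\upsilon(\bc)-\inv(c)}\oint\Psi_c(y)\prod_{i<j}\frac{y_j-y_i}{y_j-qy_i}\prod_{i=1}^L\Big(\frac{Q_i}{y_i}\Big)^{\ell_i}\frac{H(y_i)}{H(Q_i)}.
\]

Since $q<1$, the radii $|y_i|=Q_i$ are admissible. Put $y_i=Q_iw_i$ and apply Lemma \ref{lem:gauss} with $k=n$. The function $A$ is the product of $\Psi_c(y)$, the factors $(w_j-qw_i)^{-1}$ within bundles, and the factors $(y_j-y_i)/(y_j-qy_i)$ between bundles. Thus
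\[
A(1,\dots,1)=\frac{\Psi_c(Q)}{(1-q)^d}\prod_{r=1}^{n-1}\Big(\frac{1-q^r}{1-q^{r+1}}\Big)^{(n-r)N^2}=\frac{\Psi_c(Q)}{(1-q)^d\,([n]_q!)^{N^2}}.
\]
By \eqref{Pcol} the main term is $\PP_0$, and \eqref{goal} follows. \qed

\section{Asymptotics for $q>1$}\label{sec:large}

For $q>1$ the contours in \eqref{int} cannot be brought to the saddle point without crossing poles. We organize the residues into strings, and show that the term with $N$ strings of length $n$ dominates.

\subsection{Expansion into strings}

For a composition $\kappa=(\kappa_1,\dots,\kappa_k)$ of $L$, put $u_a=q^{\kappa_a}w_a$ and
\[
D_\kappa(w)=\prod_a\frac1{q^{\kappa_a}-1}\prod_{a<b}\frac{(w_a-w_b)(u_b-u_a)}{(u_a-w_b)(u_b-w_a)}.
\]
The next lemma is the analogue of \cite[Proposition 3.2.1]{BC} for contours around the origin.

\begin{lem}\label{lem:strings}
Let $F$ be symmetric, and holomorphic when all $|y_i|$ are small and nonzero. For small $r>0$,
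\[
I(F)=q^{-\binom L2}\prod_{j=1}^L(q^j-1)\sum_{k\geq1}\frac1{k!}\sum_{\kappa_1+\cdots+\kappa_k=L}\ \oint_{|w_a|=r}F(w\circ\kappa)D_\kappa(w).
\]
\end{lem}

\begin{proof}
We use induction on $L$, the case $L=1$ being clear. Integrate first over $z=y_L$, and apply the inductive hypothesis to the result. At $(y_1,\dots,y_{L-1})=w\circ\kappa$, the factors of the kernel that involve $z$ telescope to $R(z)=\prod_a(z-w_a)/(z-u_a)$.

Now shrink the $z$-contour to radius $r$. The residue at $u_a$ lengthens string $a$ by one, and the remaining integral adds a string of length one. Let $\kappa^+,u^+,R^+$ be the data of the new configuration, and let $a$ be the string that received $z$. In both cases, substitution in the product defining $D_\kappa$ shows that the weight of the term is
\[
q\,D_{\kappa^+}(w)\Res_{z=u_a^+}\frac{R^+(z)}z.
\]
For fixed $\kappa^+$, the sum over $a$ is $qD_{\kappa^+}\cdot(R^+(\infty)-R^+(0))=q^{1-L}(q^L-1)D_{\kappa^+}$, as required.
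\end{proof}

To apply the lemma we symmetrize the integrand of \eqref{int}. The function $(T_i-q)F$ is $y_{i+1}-qy_i$ times a function symmetric in $y_i,y_{i+1}$. After multiplication by the kernel it becomes antisymmetric in these variables, so $I(T_iF)=qI(F)$. Hence $\GG_\lambda(\rho)=I\big(\Phi\prod_jH(y_j)\big)$, where $\Phi$ is the symmetric Laurent polynomial
\begin{align}\label{Phi}
\Phi=\frac1{[L]_q!}\sum_{v\in\mathfrak S_L}T_v\big(y^{-\ell}\Psi_c\big)
=\frac1{[L]_q!}\sum_{v\in\mathfrak S_L}v\Bigg(y^{-\ell}\Psi_c\prod_{i<j}\frac{qy_j-y_i}{y_j-y_i}\Bigg).
\end{align}
The second equality is the standard formula for the Hecke symmetrizer \cite[Chapter 5]{Mac}.

At a generic point $w\circ\kappa$, the only nonzero terms in \eqref{Phi} are \emph{shuffles}, in which each string appears in increasing order. By Lemma \ref{lem:Psi}(b), $\Phi(w\circ\kappa)=0$ if some $\kappa_a>n$.

For the remaining $\kappa$, move the contours through $|w_a|=rq^{\vartheta(n-\kappa_a)/2}$ for $0\leq\vartheta\leq1$, and then increase $r$ to $1$. Throughout we have $|u_a/w_b|\geq q$ and $|y_j|\leq q^{n-1}$, so no pole is crossed. At the end, the moduli in every string have geometric mean $q^{(n-1)/2}$.

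\subsection{Weights of the rows}

Let $\mathcal G$ consist of the arrays with the following properties.
\begin{itemize}
\item All $|x^{[m]}_j|\leq t^{1/4}$, and every molecule has diameter at most $t^{1/8}$.
\item The intervals spanned by the molecules of consecutive rows are disjoint and interlace.
\item The molecules of row $N$ are at least $t^{1/4}$ apart.
\end{itemize}
Under $\PP_0$ the diameters have exponential tails, and the gaps of $\mathrm{GUE}_N$ have bounded densities. So the first two conditions fail with probability $O(t^{-1/2})$. The third fails with probability $O(t^{-3/4})$, by the repulsion of GUE eigenvalues. This gives the first half of \eqref{goal}.

For an array in $\mathcal G$, the colours $i<j$ contribute to row $m$ the exponent
\[
\sum_{p\text{ in row }m}\big(\min(p_i,p_j)+\mathbf 1_{p_i>p_j}\big)-\sum_{p\text{ in row }m-1}\max(p_i,p_j)-(N-m).
\]
Write $\lambda,\ell,c$ for the data of row $N$, and let $s_a=s(p^{[N]}_a)$. The word $c$ is a concatenation of permutations. Summing the exponents and using Proposition \ref{prop:int} gives
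\begin{align}\label{J}
\PP=q^{-\inv(c)}\,J\prod_{1\leq j\leq m\leq N}q^{-\fl(\eta^{[m]}_j)},
\qquad
J=\frac{\GG_\lambda(\rho)}{\tilde H(1)^N}\prod_{a=1}^N\prod_{k=0}^{n-1}q^{k\,\ell_{(a-1)n+k+1}}.
\end{align}
We estimate $J$ by Lemma \ref{lem:strings}, dividing the terms into three groups.

\subsection{Short strings}

Suppose that some $\kappa_a<n$. There is an integer $\ell_0$ with all $\ell_i=\ell_0+O(t^{3/4})$. By the first expression in \eqref{Phi}, $\Phi\prod_jy_j^{\ell_0}$ has exponents $O(t^{3/4})$, and its coefficients have total size $O(t^C)$. On the contours $\prod_j|y_j|=q^{L(n-1)/2}$. So $\Phi$, multiplied by the power of $q$ in $J$, is $e^{O(t^{3/4})}$. The function $D_\kappa$ is bounded there.

Let $g(u)=\log H(e^u)$, and let $S_k$ be the sum of $g(\log|y|)$ over a string of length $k$ on its final contour. Each such point $\log|y|$ is the midpoint of two adjacent points for length $k+1$. Also $g''\geq\epsilon t$ by \eqref{var}. Hence, for $k<n$,
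\[
S_k\leq S_{k+1}-\tfrac12(g_-+g_+)-\epsilon' t\leq\frac k{k+1}S_{k+1}-\epsilon' t,
\]
where $g_\pm$ are the values at the two ends of the longer string. Since $S_n=\log\tilde H(1)$, we get $\prod_j|H(y_j)|\leq\tilde H(1)^Ne^{-\epsilon' t}$. These terms therefore contribute $O(e^{-\epsilon't/2})$ to $J$.

\subsection{Interleaved strings}

Now let $\kappa=(n,\dots,n)$. Move the contours to $|w_a|=e^{a/t}$, where every denominator in \eqref{Phi} has modulus at least $\epsilon/t$. The indices occupied by one string have total position $\sm+O(t^{3/4})$. So the corresponding power of $w_a$, multiplied by $\tilde H(w_a)/\tilde H(1)$, is bounded.

Let a shuffle assign $y_i=q^{k(i)}w_a$, and let $r_a(i)$ be the number of indices at most $i$ in string $a$. Summation by parts gives
\[
\sum_{i=1}^L\Big(k(i)-\frac{n-1}2\Big)\ell_i=\frac12\sum_{i=1}^{L-1}(\ell_{i+1}-\ell_i)\sum_ar_a(i)\big(n-r_a(i)\big).
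\]
Call the shuffle a \emph{block} shuffle if each string occupies $n$ consecutive indices. For block shuffles the right side is $O(t^{1/8})$, and the factor $q^{-\sum k(i)\ell_i}$ in $y^{-\ell}$ cancels the power of $q$ in $J$ exactly. For any other shuffle, some $r_a(i)$ lies strictly between $0$ and $n$ at an index $i$ divisible by $n$. The right side is then at least $t^{1/4}/2$. Such shuffles contribute $O(e^{-\epsilon t^{1/4}})$ to $J$.

\subsection{Completing the proof of Theorem \ref{thm:main}(b)}

The $N!$ block shuffles cancel the factor $1/N!$ in Lemma \ref{lem:strings}, so we may take $y=w\circ(n,\dots,n)$. The product in \eqref{Phi} equals
\[
([n]_q!)^N\prod_{a<b}\ \prod_{i=0}^{n-1}\frac{q^nw_b-q^iw_a}{w_b-q^iw_a}.
\]
We multiply this by $\Psi_c$, which is given by Lemma \ref{lem:Psi}(c), and by
\[
D_\kappa=(q^n-1)^{-N}\prod_{a<b}\frac{q^n(w_b-w_a)^2}{(w_b-q^nw_a)(q^nw_b-w_a)}.
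\]
All denominators cancel, so the contours can return to the unit circle. Put $K=\prod_{i=1}^{n-1}(q^i-1)$. We obtain
\[
q^{-\inv(c)}J=\oint A(w)\prod_{a<b}(w_b-w_a)\prod_{a=1}^Nw_a^{-s_a}\frac{\tilde H(w_a)}{\tilde H(1)}+O\big(e^{-\epsilon t^{1/4}}\big),
\]
where
\[
A(w)=q^{-\binom L2}K^N\prod_{a<b}q^n\prod_{i=1}^{n-1}(q^nw_b-q^iw_a).
\]
Since $\binom L2=N\binom n2+n^2\binom N2$,
\[
A(1,\dots,1)=\Big(Kq^{-\binom n2}\Big)^{N(N+1)/2}=\prod_{i=1}^{n-1}(1-q^{-i})^{N(N+1)/2}.
\]
This is one normalizing constant of $\PP_{\rm aff}$ for each molecule of the array. By \eqref{J} and Lemma \ref{lem:gauss} with $k=1$, the main term of $\PP$ is $\PP_0$. The weights $q^{-\fl(\eta)}$ are summable, and only polynomially many values of $x$ occur in $\mathcal G$. So the errors total $O(t^{-1/2})$, which proves \eqref{goal}. \qed

\section{Tilings of the Aztec diamond}\label{sec:aztec}

In this section we express the $n$-tilings through $\GG$ and $\GG^*$, and couple them to the process \eqref{process}.

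\subsection{The weight of an $n$-tiling}

By \cite[Section 2]{KN}, the diagonals of an $n$-tiling form a sequence
\[
\emptyset=\nu^{[0]}\subset\lambda^{[1]}\supset\nu^{[1]}\subset\cdots\subset\lambda^{[M]}\supset\nu^{[M]}=\emptyset.
\]
In each colour, the ascending steps add horizontal strips. The descending steps remove vertical strips, with weight $\beta$ per box.

A factor $q$ is attached to each of four local domino patterns between colours $i<j$. The first three together say that colour $i$ crosses an edge $(z,z+1)$ in an ascending step, while colour $j$ crosses the same edge or ends at $z$. These are the weights of $\Gamma(1)$. The fourth says that, in a descending step, colour $j$ leaves a site at which colour $i$ stays.

The move $u_{z,i}$ changes $\psi$ by $\#\{j>i\text{ at }z\}-\#\{j<i\text{ at }z+1\}$. Its weight in $\GG^*$ is therefore
\begin{align}\label{dualmove}
q^{\#\{j<i\,:\ \text{colour $j$ is present at $z+1$}\}}.
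\end{align}
Let $\hat\beta$ be the specialization with $H(y)=1+\beta y$. By Section \ref{ssec:spec} its moves are made in decreasing order. So \eqref{dualmove} counts the smaller colours that stay at $z+1$, which is the fourth pattern. The weight of the $n$-tiling is thus
\begin{align}\label{zigzag}
\prod_{m=1}^M\GG_{\lambda^{[m]}/\nu^{[m-1]}}(1)\ \GG^*_{\lambda^{[m]}/\nu^{[m]}}(\hat\beta).
\end{align}

\subsection{Proof of Theorem \ref{thm:aztec}}

We use the resampling that underlies the shuffling algorithm of \cite{KN}. Wherever the sequence reads $\lambda\supset\pi\subset\nu$, erase $\pi$ and insert $\kappa$ with probability proportional to $\GG_{\kappa/\lambda}(1)\GG^*_{\kappa/\nu}(\hat\beta)$. By \eqref{cauchy}, the new sequence has a law of the same product form, with these two steps interchanged. Also $\kappa/\nu$ is a vertical strip in each colour.

Repeat this until all the ascending steps come first. By \eqref{cauchy}, the first $N$ terms then have the law \eqref{process} with $H(y)=(1+\beta y)^M$, and $t\asymp M$. Only $m-1$ descending steps have passed the $m$-th ascending step. So each active particle of $\lambda^{[m]}$ has moved by less than $N$.

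Such displacements vanish on the scale $M^{1/2}$. For $q<1$ they leave the words $c^{[m]}$ unchanged with probability tending to one, because the gaps within each row tend to infinity in probability. Theorem \ref{thm:main} now gives (a) and the first claim of (b).

For the second claim of (b), sum \eqref{zigzag} over all diagonals other than $\lambda^{[m]}$, using \eqref{cauchy}. This shows that $\lambda^{[m]}$ is distributed exactly as the top row of \eqref{process} with $N=m$ and $H(y)=(1+\beta y)^{M-m+1}$. Theorem \ref{thm:main}(b) applies to it.

For (c), conjugate every partition and reverse the order of the colours. This exchanges particles with holes and reverses the order on the pairs $(z,i)$, so it exchanges the two kinds of strips. The weight \eqref{move} of a move of colour $i$ becomes $q^{n-i}$ times the weight \eqref{dualmove} of the conjugate move at parameter $q^{-1}$. The weight \eqref{dualmove} becomes $q^{i-1}$ times the weight \eqref{move} of the conjugate move at $q^{-1}$. In each colour, the total number of boxes added equals the total number removed. Read backwards, the conjugate sequence therefore has the weight \eqref{zigzag} with parameters $(q^{-1},q^{n-1}\beta)$. \qed

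\end{document}
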